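\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cp}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\title{Spherical sets avoiding one angle in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How large can a subset of the unit sphere in $\R^n$ be if no two of its points have inner product $t$? The case $t=0$ is the Double Cap Conjecture, which was proved recently. For other $t$, DeCorte and Pikhurko proposed a construction with one or two caps and conjectured that it is optimal when $n=3$ and $t\le\cos(2\pi/5)$. We prove that, for every $t\in(-1,1/7)$ and all large $n$, this construction is exactly optimal and gives all the extremal sets. The constant $1/7$ is best possible: beyond it the number of caps grows, and we find the maximum asymptotically for all $t<1/3$ outside a sequence of thresholds. We also show that the original conjecture for $n=3$ is false when $0.3\le t\le\cos(2\pi/5)$.
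\end{abstract}

\section{Introduction}

In 1974 Witsenhausen \cite{W} asked for the largest measure of a subset of the sphere $S^{n-1}\subset\R^n$ without orthogonal pairs. More generally, call $I\subset S^{n-1}$ \emph{$\{t\}$-avoiding} if $\ip xy\ne t$ for all $x,y\in I$, and let $\alpha_t(n)$ be the supremum of the normalised measures of such sets. Witsenhausen showed that $\alpha_0(n)\le1/n$, and Frankl and Wilson \cite{FW} obtained an exponentially small bound. Kalai \cite{K} conjectured that two opposite caps of radius $\pi/4$ are optimal. DeCorte and Pikhurko \cite{DP} proved $\alpha_0(3)<0.313$, and this was lowered in \cite{DOV,BKOV,C}, down to $0.2953$. In October 2026 Ibiapina, Gomes, Pio, Belo and Ferreira \cite{I} proved Kalai's Double Cap Conjecture for all $n\ge3$.

Their proof deforms sets by pairs of linear maps that preserve orthogonality, a symmetry which is special to $t=0$. For other $t$ there is a conjecture in the last section of \cite{DP}. Write $t=\cos2r$ with $0<r\le\pi/2$, and let $V(\rho)$ be the measure of a cap of geodesic radius $\rho$. An open cap of radius $r$ is $\{t\}$-avoiding. If $-1/2<t\le0$, the opposite cap of radius $\pi-3r$ can be added to it, and if $t\ge0$ there is room for a second cap of radius $r$. Hence $\alpha_t(n)$ is at least
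\[
 b_t(n):=\begin{cases}
 V(r), & -1\le t\le-1/2,\\
 V(r)+V(\pi-3r), & -1/2\le t\le0,\\
 2V(r), & 0\le t<1.
 \end{cases}
\]
DeCorte and Pikhurko conjectured that $\alpha_t(3)=b_t(3)$ for $-1\le t\le\cos(2\pi/5)$. For $t\le-1/2$, such an equality says that the isodiametric inequality survives when just one distance is forbidden.

Our main result, Theorem~\ref{thm:main}, is that for every $\e>0$ and all $n\ge n_0(\e)$,
\[
 \alpha_t(n)=b_t(n)\qquad\text{whenever}\quad -1+\e\le t\le\tfrac17-\e,
\]
and that the sets just described are the only extremal ones. So in high dimension the double cap theorem extends to every obtuse angle and to a range of acute ones. This range is sharp. By Theorem~\ref{thm:k}, for $k\ge3$ and $n\to\infty$,
\[
 \alpha_t(n)=(k+o(1))V(r)\qquad\text{whenever}\quad\frac{k-2}{3k-2}<t<\frac{k-1}{3k+1},
\]
and the first of these intervals begins at $1/7$. The construction behind this also disproves the conjecture of \cite{DP} as stated (Theorem~\ref{thm:counter}). We do not settle obtuse angles in small dimensions.

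As in the work of Ellis, Keller and Lifshitz \cite{EKL} on families with one forbidden intersection size, we first find the approximate structure and then remove the error. The first step uses a density increment in the spirit of Frankl and R\"odl \cite{FR}, together with a second variation at an optimal pair. Second variations of a different kind, and unions of rotated copies, are used in \cite{I}; we do not use the theorem proved there. The last step is modelled on Fuglede's treatment \cite{Fu} of nearly spherical domains.

Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:constr} gives the constructions. In Section~\ref{sec:gap} we show that typical inner products stay far from a forbidden value, and in Section~\ref{sec:small} we draw two consequences. Section~\ref{sec:approx} finds the approximate structure of large avoiding sets, Section~\ref{sec:local} treats sets close to a cap, and Section~\ref{sec:main} proves the main result. Section~\ref{sec:open} lists what remains open.

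\section{Preliminaries}\label{sec:prelim}

The normalised surface measure on a sphere of any dimension is denoted by $\lambda$. Passing to subsets of full measure, we take all sets to be Borel. We write $\dist$ for geodesic distance and $\cp(e,\rho)$ for the open cap with centre $e$ and radius $\rho$. On $S^{n-1}$, the derivative $w=V'$ is $\Theta(\sqrt n)\sin^{n-2}\rho$. Thus $V$ is log-concave, and strictly convex on $[0,\pi/2]$. We put $V(\rho)=0$ for $\rho<0$.

A pair $(E,F)$ of subsets of $S^{N-1}$ \emph{avoids} $\tau\in\R$ if $\ip xy\ne\tau$ for all $x\in E$, $y\in F$. Rotating two points at random shows that then
\begin{equation}\label{eq:trivial}
 \lambda(E)+\lambda(F)\le1,\qquad\text{provided }|\tau|\le1.
\end{equation}
A coordinate of a uniform point of $S^{N-1}$ has density $\Theta(\sqrt N)(1-s^2)^{(N-3)/2}$, and exceeds $s\in[0,1]$ with probability at most $(1-s^2)^{(N-1)/2}$. So if $X$ has density at most $e^L$, then for every unit vector $z$
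\begin{equation}\label{eq:moment}
 \E\ip Xz^2=O((1+L)/N).
\end{equation}

Let $(T_sf)(x)$ be the average of $f$ over $\{y:\ip xy=s\}$; this is the adjacency operator of \cite{DP}. Let $f_k$ be the component of $f\in L^2(S^{N-1})$ in the spherical harmonics of degree $k$. The formulas of Funk--Hecke, Laplace and Poisson (see \cite{DX}) give
\begin{gather}
 T_sf_k=\E\big(s+i\sqrt{1-s^2}\,\xi\big)^k\,f_k,\label{eq:laplace}\\
 \sum_{k\ge0}\rho^k\|f_k\|_2^2=\iint\frac{(1-\rho^2)f(x)f(y)}{|x-\rho y|^N}\dd\lambda(x)\dd\lambda(y),\label{eq:poisson}
\end{gather}
where $\xi$ is a coordinate of a uniform point of $S^{N-2}$ and $0\le\rho<1$.

The relative entropy of a probability measure $\mu$ with respect to $\lambda$ is written $D(\mu)$. Gibbs' inequality states that $D(\mu)\ge\int\phi\dd\mu-\log\int e^\phi\dd\lambda$.

We need two further known results. The first is L\'evy's isoperimetric inequality (see \cite{L}): among subsets of the sphere of given measure, caps have the smallest geodesic neighbourhoods. The second is due to Fathi \cite{Fa}. If random vectors $Z,Z'$ in $\R^N$ have relative entropies $D,D'$ with respect to the standard Gaussian measure, then they can be coupled so that
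\begin{equation}\label{eq:fathi}
 \E|Z-Z'|^2\le2D+2D'-2\ip{\E Z}{\E Z'}.
\end{equation}
It is stated in \cite{Fa} for $\E Z=0$, and the general case follows by translating $Z$.

\section{Truncated caps}\label{sec:constr}

Let $e_1,\dots,e_k\in S^{n-1}$ be the vertices of a regular simplex centred at the origin, and put $\nu_{ij}=(e_i-e_j)/|e_i-e_j|$. Define
\[
 I_i=\{x\in\cp(e_i,r):\ip x{\nu_{ij}}>\sin r\text{ for all }j\ne i\}.
\]
The forbidden Euclidean distance is $2\sin r$. Two points of the same $I_i$ are closer than this, and points of different $I_i$ are further apart. So $\bigcup_iI_i$ is $\{t\}$-avoiding. Croft \cite{Cr} truncated discs in the plane in a similar way.

\begin{proposition}\label{pr:lower}
If $k\ge2$ and $\frac{k-2}{3k-2}<t<1$ are fixed, then $\alpha_t(n)\ge(k-o(1))V(r)$ as $n\to\infty$.
\end{proposition}
\begin{proof}
For a uniform point $x$ of $\cp(e_i,r)$, the product $\ip x{\nu_{ij}}$ tends in probability to $\cos r\,\ip{e_i}{\nu_{ij}}=\cos r\sqrt{k/(2k-2)}$. Since $\tan^2r=(1-t)/(1+t)$, this exceeds $\sin r$ precisely when $t>\frac{k-2}{3k-2}$.
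\end{proof}

\begin{theorem}\label{thm:counter}
If $0.3\le t\le\cos(2\pi/5)$, then $\alpha_t(3)>0.195>b_t(3)$.
\end{theorem}
\begin{proof}
Here $b_t(3)=1-\cos r\le1-\sqrt{0.65}<0.194$. Take $k=3$, with the $e_i$ on the equator, and measure angles in degrees. We have $\sin r\le\sqrt{0.35}$ and $\cos r\le\cos36^\circ$. Hence, at height $z\in[-0.58,0.58]$, the set $I_i$ contains all points whose longitude differs from that of $e_i$ by less than
\[
 \psi(z)=\min\left\{\arccos\frac{\cos36^\circ}{\sqrt{1-z^2}},\ 60^\circ-\arcsin\frac{\sqrt{0.35}}{\sqrt{1-z^2}}\right\}.
\]
Height and longitude are independent and uniform on $S^2$, so the three sets have total measure at least $\frac1{60}\int_0^{0.58}\psi$. Both entries of the minimum are concave, so the trapezoid rule underestimates this integral. At $z=0$, $0.3$, $0.5$, $0.55$, $0.58$ the values of $\psi$ exceed $23.7$, $21.6$, $16.9$, $14.3$, $6.7$. The integral is therefore at least $11.74>60\cdot0.195$.
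\end{proof}

\section{Inner products near a forbidden value}\label{sec:gap}

\begin{theorem}\label{thm:gap}
Let $\e>0$ and let $N$ be large in terms of $\e$. Suppose that $E,F\subset S^{N-1}$ have positive measure and that $(E,F)$ avoids $\tau$. If $X\in E$ and $Y\in F$ are independent and uniform, then
\[
 (\lambda(E)\lambda(F))^{1/N}\le\E|\ip XY-\tau|+\e.
\]
\end{theorem}
\begin{proof}
Fix $\eta\in(0,1/2)$ and put $\gamma=1-\eta$, $M=\log(1/\eta)$. A \emph{configuration} in dimension $N$ is a pair $(E,F)$ in $S^{N-1}$ avoiding some $\tau\in\R$, together with probability measures $\mu$ on $E$ and $\nu$ on $F$. Let $W=\ip XY$ for independent $X\sim\mu$, $Y\sim\nu$, and let $d=\E|W-\tau|$. The \emph{value} of the configuration is
\[
 \Phi=-D(\mu)-D(\nu)-\gamma N\log(\eta+d).
\]
Let $\Phi_N\le MN$ be the supremum of the values. We show that $\Phi_n\le\eta n$ for all large $n$. For uniform $\mu,\nu$ this gives $(\lambda(E)\lambda(F))^{1/n}\le e^\eta(\eta+d)^{1-\eta}$, and the theorem follows on taking $\eta$ small.

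Suppose that $\Phi_n>\eta n$ for infinitely many $n$. For each of these, choose $N\in[2,n]$ maximising $\Phi_N+MN$. Then $N\ge n/2$, $\Phi_N>\eta N$ and $\Phi_{N-1}\le\Phi_N+M$. Take a configuration with $\Phi\ge\Phi_N-1$ in which $(\mu,\nu)$ is optimal for the given $E,F,\tau$. It exists because the sublevel sets of $D$ are weakly compact in $L^1$. Below, $C$ denotes various constants independent of $N$.

Since $\Phi>0$, we have $Q:=\eta+d\le1$ and $D(\mu)+D(\nu)\le MN$. Put $\Lambda=\gamma N/Q\le CN$. By the convexity of $-\log$, the pair $(\mu,\nu)$ also maximises
\begin{equation}\label{eq:lin}
 -D(\mu)-D(\nu)-\Lambda\,\E|W-\tau|.
\end{equation}
So $\mu$ has the Gibbs density
\[
 f(x)=\one_E(x)\exp\big(D(\mu)+\Lambda(d-L(x))\big)\le e^{CN},\qquad L(x)=\E|\ip xY-\tau|.
\]
All that we prove about $f$ holds by symmetry for the density $f'$ of $\nu$.

\emph{Step 1: slices.} Write $\bar s=\sqrt{1-s^2}$. Fix a unit vector $z$ and $s\in(-1,1)$ with $p(s):=(T_sf)(z)>0$. Let $\mu_s$ be $\mu$ conditioned on $\ip Xz=s$, and let $\ell=\int L\dd\mu_s$. Regarding $\mu_s$ as a measure on $S^{N-2}$, we have
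\[
 D(\mu_s)=D(\mu)+\Lambda(d-\ell)-\log p(s).
\]
Let $\nu_u$ be $\nu$ conditioned on $\ip Yz=u$, and let $\ell_u$ be the mean of $|W-\tau|$ under $\mu_s\times\nu_u$. After rescaling, the two slices avoid $(\tau-su)/(\bar s\bar u)$. They form a configuration in dimension $N-1$ with $\ell_u/(\bar s\bar u)$ in place of $d$. Hence
\[
 \Phi+M+1\ge-D(\mu_s)-D(\nu_u)+\gamma(N-1)\log\bar u-\gamma(N-1)\log(\eta+\ell_u/\bar s).
\]
Average this over $u=\ip Yz$. Because $\gamma<1$, the function $\bar u^{-\gamma(N-1)}$ has bounded mean when $u$ is a coordinate of a uniform point. So the chain rule for entropy and Gibbs' inequality give
\[
 \E\big[-D(\nu_u)+\gamma(N-1)\log\bar u\big]\ge-D(\nu)-C.
\]
Applying Jensen's inequality to the last term, with $\E\ell_u=\ell$, we obtain
\[
 \log p(s)\le C+\gamma N\log\frac{\eta+\ell/\bar s}Q-\Lambda(\ell-d).
\]
Now use $\log x\le x-1$, once for $x=(\eta+\ell)/Q$ and once for $x=(\eta+\ell/\bar s)/Q$:
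\begin{equation}\label{eq:slice}
 p(s)\le C\bar s^{-\gamma N},\qquad p(s)\le C\exp\big(\Lambda\ell(1/\bar s-1)\big).
\end{equation}
By the first bound, $\ip Xz$ has density at most $C\sqrt N\,\bar s^{\eta N-3}$. Therefore
\begin{equation}\label{eq:fourth}
 \E\ip Xz^4\le C/N^2\quad\text{and}\quad\E\ip Yz^4\le C/N^2\quad\text{for all unit }z.
\end{equation}
Passing to a subsequence, we may assume that $\sqrt N|\tau|$ tends to infinity or is bounded.

\emph{Step 2: the case $\sqrt N|\tau|\to\infty$.} For a kernel $k\in L^2(\mu\times\nu)$, let $k^\circ$ be its projection onto the kernels with mean zero in each variable. Perturb $\mu,\nu$ in \eqref{eq:lin} by factors $1+x\phi$ and $1\pm x\psi$, where $\phi,\psi$ are bounded and have mean zero. The terms of order $x^2$ show that the integral operator with kernel $|W-\tau|^\circ$ has norm at most $1/\Lambda$.

We have $|W-\tau|=|\tau|-\operatorname{sgn}(\tau)W+R$ with $0\le R\le2W^2/|\tau|$. By \eqref{eq:fourth}, $\|R\|_2=o(N^{-1/2})$ and $\|W-W^\circ\|_2=O(1/N)$. So $W$ differs from $-\operatorname{sgn}(\tau)|W-\tau|^\circ$ by a kernel of $L^2$-norm $o(N^{-1/2})$. The operator with kernel $W$ has the same $N$ nonzero singular values $\sigma_j$ as the matrix $S^{1/2}S'^{1/2}$, where $S=\E XX^{\mathsf T}$ and $S'=\E YY^{\mathsf T}$. Testing on its singular functions and using Bessel's inequality, we get
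\[
 N(\det S\det S')^{1/(2N)}\le\sum_j\sigma_j\le N/\Lambda+o(1)=Q/\gamma+o(1).
\]
On the other hand, $\int\ip x{S^{-1}x}^{-N/2}\dd\lambda=\sqrt{\det S}$ and $\E\ip X{S^{-1}X}=N$. So the inequalities of Gibbs and Jensen give $N(\det S)^{1/N}\ge e^{-2D(\mu)/N}$, and likewise for $S'$. Thus $v:=e^{-(D(\mu)+D(\nu))/N}\in[\eta,1]$ satisfies $Q\ge\gamma v-o(1)$, and
\[
 \Phi/N=\log v-\gamma\log Q\le-\gamma\log\gamma+o(1).
\]
As $-\gamma\log\gamma<\eta$, this contradicts $\Phi\ge\eta N-1$.

\emph{Step 3: the case $|\tau|\le C/\sqrt N$.} By \eqref{eq:fourth}, $L\le C/\sqrt N$ everywhere, so \eqref{eq:slice} gives $p(s)\le C\exp(C\sqrt Ns^2/\bar s)$. Let $P(\rho)=\sum_k\rho^k\|f_k\|_2^2$, and fix $\rho_0<1$. By \eqref{eq:poisson},
\[
 P(\rho)\le C\sqrt N\,\sup_z\int_{-1}^1\frac{\bar s^{N-3}p(s)}{(\bar s^2+(s-\rho)^2)^{N/2}}\dd s.
\]
Let $\rho\le\rho_0$. The range where $\bar s$ is below a small constant contributes $o(1)$, since $p\le e^{CN}$ and the denominator is at least $(1-\rho_0)^N$. Elsewhere the integrand is at most $C'\exp(C'\sqrt Ns^2-N(s-\rho)^2/5)$, with $C'$ depending on $\rho_0$. Hence $P(\rho)\le C'\exp(C'\sqrt N\rho^2)$, after enlarging $C'$. For $\rho\le N^{-1/4}$ we also have $P(\rho)-1\le\rho N^{1/4}P(N^{-1/4})$. Altogether,
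\[
 P(\rho)-1\le C'\rho N^{1/4}\exp(C'\sqrt N\rho^2)\qquad(0\le\rho\le\rho_0).
\]
By \eqref{eq:laplace}, the $k$th eigenvalue of $T_\tau$ has modulus at most $\E\zeta^k$, where $\zeta^2=\tau^2+(1-\tau^2)\xi^2\le1$. We have
\[
 \sum_{k\ge1}\E\zeta^k\,\|f_k\|_2^2\le\E\big[(P(\zeta)-1)\one_{\zeta\le\rho_0}\big]+\mathbb P[\zeta>\rho_0]\,\|f\|_2^2.
\]
The first term is $O(N^{-1/4})$. The second is $o(1)$ if $\rho_0$ is close enough to $1$, because $\|f\|_2^2\le e^{CN}$. The same holds for $f'$, so $\ip f{T_\tau f'}=1+o(1)$. But this inner product is zero, since $(E,F)$ avoids $\tau$.
\end{proof}

Theorem~\ref{thm:gap} and \eqref{eq:moment} immediately give the following spherical statement of Frankl--R\"odl type.

\begin{corollary}\label{cor:FR}
For every $\e>0$ there is $\sigma>0$ such that, for large $N$, if a pair $(E,F)$ in $S^{N-1}$ avoids $\tau$ and $\lambda(F)\ge e^{-\sigma N}$, then $\lambda(E)\le(|\tau|+\e)^N$.
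\end{corollary}

\section{Small distances and expansion}\label{sec:small}

The next lemma turns one small forbidden distance into an interval of forbidden distances.

\begin{lemma}\label{lm:fill}
For every $\e\in(0,1/2)$ there is $\sigma>0$ such that, for large $N$, each $E\subset S^{N-1}$ can be assigned a subset $E^*$ with $\lambda(E\setminus E^*)\le e^{-\sigma N}$ and the following property. If $1/N\le\delta\le1/4$ and $|x-y|\ne\delta$ on $E\times F$, then $|x-y|>(1-\e)\delta$ on $E^*\times F^*$.
\end{lemma}
\begin{proof}
Choose constants $\sigma\ll\e'\ll\e$. Let $E^*$ consist of those $x\in E$ for which $(T_{\cos\eta}^2\one_E)(x)\ge e^{-2\sigma N}$ for every $\eta=2^{-j}\in[1/N,1/2]$. If $B\subset E$ is the set where this fails for a given $\eta$, then
\[
 \lambda(B)^2\le\|T_{\cos\eta}\one_B\|_2^2=\ip{\one_B}{T_{\cos\eta}^2\one_B}\le e^{-2\sigma N}\lambda(B).
\]
There are $O(\log N)$ values of $\eta$, so $\lambda(E\setminus E^*)\le e^{-\sigma N}$.

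Suppose that $x\in E^*$, $y\in F^*$ and $|x-y|\le(1-\e)\delta$. Take $\eta$ with $\delta\le\eta<2\delta$ and a two-dimensional subspace $\Pi$ containing $x$ and $y$. Two random steps of length $\eta$ from $x$ end at a point $p+au$. Here $p\in\Pi$, $a=\sqrt{1-|p|^2}$, and $u$ is a uniform unit vector in $\Pi^\perp$, independent of $p$. The inner product of this point with $x$ is $\cos^2\eta+\xi\sin^2\eta$, with $\xi$ as in \eqref{eq:laplace}, and its direction from $x$ is uniform. So, except with probability $4e^{-\e'^2(N-2)/2}$,
\[
 |p-x\cos^2\eta|\le3\e'\eta,\qquad a^2=1-\cos^4\eta+O(\e'\eta^2).
\]
Hence for some such $p$ the set $\{u:p+au\in E\}$ has measure at least $\frac12e^{-2\sigma N}$. Choose $q$ and $b$ for $y$ and $F$ in the same way. Then
\[
 |(p+au)-(q+bu')|^2=|p-q|^2+(a-b)^2+2ab(1-\ip u{u'}),
\]
where $|p-q|^2+(a-b)^2\le(1-\e/2)\delta^2$ and $\delta^2\le ab\le9\delta^2$. So the two sets of unit vectors in $\Pi^\perp$ avoid some $\tau\in[1/2,1-\e/36]$. For small $\sigma$ this contradicts Corollary~\ref{cor:FR}.
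\end{proof}

\begin{lemma}\label{lm:expand}
For every $\e\in(0,1/2)$ there is $m_0>0$ such that the following holds for large $N$. If a pair $(E,F)$ in $S^{N-1}$ avoids $\kappa$, where $1-\kappa^2\ge\e/N$, and $m:=1-\lambda(F)\le m_0$, then
\[
 \lambda(E)\le\e mB^{N/2},\qquad B:=\kappa^2+\e(1-\kappa^2).
\]
\end{lemma}
\begin{proof}
Replacing $F$ by $-F$, assume $\kappa\ge0$. By \eqref{eq:trivial}, $\lambda(E)\le m$, so assume $m>0$. Take $\lfloor m_0/m\rfloor$ independent random rotations. Let $E'$ be the union of the images of $E$, and $F'$ the intersection of the images of $F$. Then $(E',F')$ avoids $\kappa$ and $\lambda(F')\ge1-m_0$. For some outcome, $\lambda(E')\ge m_0\lambda(E)/(4m)$. So it suffices to prove that $\lambda(E')\le\frac14\e m_0B^{N/2}$.

Let $\delta=\sqrt{2-2\kappa}$, so that $\delta^2/2\le1-\kappa^2\le\delta^2$. Take $\sigma$ from Lemma~\ref{lm:fill} for $\e/10$. Choose $\delta_0\le1/4$ such that $B\ge e^{-(1-\e/2)\delta^2}\ge e^{-\sigma}$ whenever $\delta\le\delta_0$. If $\delta>\delta_0$, then $\lambda(E')=o(B^{N/2})$ by Corollary~\ref{cor:FR}.

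If $\delta\le\delta_0$, put $\delta'=(1-\e/10)\delta$. The $\delta'$-neighbourhood of $E'^*$ misses $F'^*$, so it has measure at most $2m_0$. Let $\pi/2-b$ be the radius of a cap of measure $2m_0$. The isoperimetric inequality and the bound $\cos(x+\delta')\le e^{-x\delta'-\delta'^2/2}\cos x$ give
\[
 \lambda(E'^*)\le2m_0\,e^{-(N-2)(b\delta'+\delta'^2/2)}\le2m_0\,e^{-b\sqrt{\e N}/2}B^{N/2}.
\]
Taking $m_0$ small makes $b\sqrt N$ as large as we wish. Finally, $\lambda(E'\setminus E'^*)\le e^{-\sigma N}=o(B^{N/2})$.
\end{proof}

\section{Approximate structure}\label{sec:approx}

From now on, $n\to\infty$ along a sequence and $t=t(n)\to t_\infty\in(-1,1/3)$. All sets may depend on $n$, and we pass to subsequences freely. Put
\[
 \theta=2r,\qquad V=V(r),\qquad c=\frac{w(r)}V\sim n\cot r,\qquad g=\frac{3t-1}{1+t}.
\]
Then $V=e^{o(n)}\sin^nr$, and $t+\sin^2r=\cos^2r$, $t-\sin^2r=g\cos^2r$. Call $E$ a \emph{cluster at $e$} if $\lambda(E)=\Omega(V)$ and $\dist(x,e)=r+o(1)$ uniformly for $x\in E$.

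\begin{proposition}\label{pr:clusters}
Let $I$ be $\{t\}$-avoiding with $\lambda(I)\ge V$. Then, apart from a set of measure $o(\lambda(I))$, the set $I$ is a union of boundedly many clusters $I_1,\dots,I_j$, at points $e_1,\dots,e_j$ with $\ip{e_i}{e_{i'}}\le g+o(1)$ for $i\ne i'$.
\end{proposition}
\begin{proof}
Let $X,Y$ be independent and uniform in $I$. Let $X',Y'$ be their projections onto the span of the top $\lfloor\sqrt n\rfloor$ eigenvectors of $\E XX^{\mathsf T}$. The other eigenvalues are at most $n^{-1/2}$ and have sum at most $1$, so $\E\ip{X-X'}{Y-Y'}^2\le n^{-1/2}$.

Split $I$ into $e^{o(n)}$ cells, on each of which the projection varies by at most $1/n$. With probability $1-o(1)$, the cells of $X$ and $Y$ have measure at least $e^{-o(n)}\sin^nr$, and the mean of $|\ip{X-X'}{Y-Y'}|$ over this pair of cells is $o(1)$. The cell of $X$ lies in a cap of measure at most $(1-|X'|^2+o(1))^{(n-1)/2}$. So in this event $|X'|,|Y'|\le\cos r+o(1)$. Theorem~\ref{thm:gap}, applied to the two cells, gives $|\ip{X'}{Y'}-t|\ge\sin^2r-o(1)$. Thus, with probability $1-o(1)$, the points $X',Y'$ are either
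\begin{itemize}
\item \emph{close}: $\ip{X'}{Y'}\ge\cos^2r-o(1)$, so that they have norm $\cos r+o(1)$ and are at distance $o(1)$; or
\item \emph{far}: $\ip{X'}{Y'}\le g\cos^2r+o(1)$.
\end{itemize}
Since $g$ tends to a negative limit, a family of pairwise far points has bounded size.

Take $L$ independent copies of $X'$, where $L\to\infty$ so slowly that, with probability $1-o(1)$, every two are close or far. Then only boundedly many copies are close to no other. By symmetry, the last copy is close to another with probability $1-o(1)$. So we can fix points of norm $\cos r+o(1)$, every two of them close or far, such that $X'$ is within $o(1)$ of one of them with probability $1-o(1)$. Normalise a maximal pairwise far subfamily to get the $e_i$. Then $X$ satisfies $\ip X{e_i}=\cos r+o(1)$ for some $i$ with probability $1-o(1)$. Discard those $i$ for which this probability tends to zero.
\end{proof}

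Given a pole $e$, write $x=e\cos\rho+u\sin\rho$ with $u\in S^{n-2}$, so that $\mathrm d\lambda(x)=w(\rho)\dd\rho\dd\lambda(u)$. The \emph{slice} $E_\rho$ is the set of $u$ for which $x\in E$. If $(E,F)$ avoids $t$, then $(E_\rho,-F_{\rho'})$ avoids
\begin{equation}\label{eq:kappa}
 \kappa(\rho,\rho')=\frac{\cos\rho\cos\rho'-t}{\sin\rho\sin\rho'}.
\end{equation}
The corresponding Euclidean distance $\delta$ satisfies
\begin{equation}\label{eq:delta}
 \frac n4\delta^2=\frac{n(\cos\theta-\cos(\rho+\rho'))}{2\sin\rho\sin\rho'}=(1+o(1))\,c\,(\rho+\rho'-\theta)
\end{equation}
when $\rho,\rho'=r+o(1)$.

\begin{proposition}\label{pr:approx}
Let $E,F$ be clusters at the same point $e$, and let $(E,F)$ avoid $t$.
\begin{enumerate}
\item[(i)] We have $\lambda(E)\lambda(F)\le(1+o(1))V^2$.
\item[(ii)] Let $r_1+r_2=\theta$ and $r_i=r+O(1/n)$. If $\lambda(E)\ge(1-o(1))V(r_1)$ and $\lambda(F)\ge(1-o(1))V(r_2)$, then, for some $e'=e+o(1)$, the sets $E,F$ differ from $\cp(e',r_1),\cp(e',r_2)$ by sets of measure $o(V)$.
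\end{enumerate}
\end{proposition}
\begin{proof}
Let $X$ be uniform in $E$. Its $u$-coordinate has density at most $e^{o(n)}$. By \eqref{eq:moment}, $\E\dist(X,e')=\arccos(\ip e{e'}\cos r)+o(1)$ uniformly in $e'$. So a point $e'$ minimising this mean is $e+o(1)$. Take it as the pole. Differentiating at the minimum shows that the new $u$-coordinate of $X$ has mean zero.

Apply Lemma~\ref{lm:fill} with $\e=1/20$ to all slices $E_\rho$ and $-F_\rho$. This gives subsets $E^*\subset E$ and $F^*\subset F$, which are Borel by the definition in that lemma and omit only a fraction $e^{-\Omega(n)}$ of $E$ and $F$. Let $U$ be the $u$-coordinate of a uniform point of $E^*$. Let $p$ be its density and $D$ its relative entropy, and put
\[
 a(u)=\operatorname*{ess\,sup}\{c(\rho-r):u\in E^*_\rho\}.
\]
Define $U',p',D',b$ in the same way from the slices $-F^*_\rho$. By \eqref{eq:delta} and Lemma~\ref{lm:fill}, which applies when $c(\rho+\rho'-\theta)\ge n^{-1/2}$,
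\[
 a(u)+b(u')\le0.3\,n|u-u'|^2+o(1).
\]
Multiply $U$ and $U'$ by independent copies of the length of a standard Gaussian vector in $\R^{n-1}$. The resulting vectors $Z,Z'$ have Gaussian relative entropies $D,D'$, and $|\E Z|=e^{-\Omega(n)}$. Couple them as in \eqref{eq:fathi}. We have $|Z-Z'|^2\ge|Z||Z'||U-U'|^2$, and $|Z||Z'|\ge0.95n$ except with exponentially small probability. Therefore
\[
 \E a(U)+\E b(U')\le\tfrac23(D+D')+o(1).
\]
By log-concavity, $\lambda(E^*)p(u)\le V(r+a(u)/c)\le Ve^{a(u)}$. So the function $\Delta=a-\log(\lambda(E^*)p/V)$ is nonnegative, and so is its analogue $\Delta'$. The last display becomes
\[
 \log\frac{\lambda(E^*)\lambda(F^*)}{V^2}+\E\Delta(U)+\E\Delta'(U')+\frac{D+D'}3\le o(1).
\]
This proves (i). In (ii) we have $V(r_i)=(1+o(1))Ve^{c(r_i-r)}$, so all four terms are $o(1)$ and $\lambda(E)=(1+o(1))V(r_1)$. By Pinsker's inequality, outside a set of $u$ of measure $o(1)$ we have $p(u)=1+o(1)$ and $a(u)=c(r_1-r)+o(1)$. Hence all but $o(V)$ of $E$ lies in $\cp(e',r_1+o(1/n))$. The same argument applies to $F$.
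\end{proof}

Taking $E=F=I_i$ in (i) shows that each cluster in Proposition~\ref{pr:clusters} has measure at most $(1+o(1))V$. Also $|\sum e_i|^2\ge0$ gives $1+(j-1)g\ge-o(1)$, so
\begin{equation}\label{eq:number}
 j\le k\qquad\text{if}\quad t_\infty<\frac{k-1}{3k+1}.
\end{equation}
With Proposition~\ref{pr:lower}, this proves the following.

\begin{theorem}\label{thm:k}
If $k\ge2$ and $\frac{k-2}{3k-2}<t<\frac{k-1}{3k+1}$ are fixed, then $\alpha_t(n)=(k+o(1))V(r)$ as $n\to\infty$.
\end{theorem}

\section{Sets close to a cap}\label{sec:local}

Throughout this section, $(E,F)$ avoids $t$, and $r_1+r_2=\theta$ with $r_i=r+O(1/n)$. We assume that, for some fixed $\e_1>0$, the parts of $E$ and $F$ in $\cp(e,r+\e_1)$ differ from $\cp(e,r_1)$ and $\cp(e,r_2)$ by sets of measure $o(V)$.

Put $H=10^{-4}$. For $|h|\le H$ define
\begin{gather*}
 A_h=E_{r_1+h/c},\qquad\varphi(h,u)=\one_{A_h}(u)-\one_{h<0},\qquad a(u)=\int_{-H}^H\varphi(h,u)\dd h,\\
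 \bar a=\int a\dd\lambda,\qquad J=\iint h\varphi\dd h\dd\lambda,\qquad K=\lambda\big(\cp(e,r_1-H/c)\setminus E\big).
\end{gather*}
Define $\varphi',b,\bar b,J',K'$ in the same way from $B_h=-F_{r_2+h/c}$ and $F$. Note that $h\varphi=|h||\varphi|$ and $J,J'=o(1)$. By \eqref{eq:delta}, $A_h$ and $B_{-h}$ are disjoint. If $S_h$ is the complement of their union, then
\[
 G:=-\bar a-\bar b=\int_{-H}^H\lambda(S_h)\dd h\ge0.
\]

\begin{lemma}\label{lm:centre}
After moving $e$ by $o(n^{-1/2})$, which preserves our assumptions, we have $\int a(u)u\dd\lambda(u)=0$.
\end{lemma}
\begin{proof}
Let $\Psi(\rho)$ decrease continuously from $1$ to $0$ on the interval $|\rho-r_1|\le H/c$, with derivative proportional to $1/w$, and be constant on either side of it. Let $e'$ maximise the integral of $\Psi(\dist(\cdot,e'))$ over $E\cap\cp(e,r+\e_1)$. Comparing $e'$ with $e$ gives
\[
 \int_{\cp(e,r_1)\triangle\cp(e',r_1)}\big|\Psi(\dist(x,e'))-\Psi(r_1)\big|\dd\lambda(x)=o(V).
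\]
For small $\e$, the integrand is below $\e$ only on a set of measure $O(\e V)$. So the two caps differ by $o(V)$. For caps of radius $r+O(1/n)$ this is equivalent to $|e-e'|=o(n^{-1/2})$, since moving the centre by $\beta$ moves a typical boundary point by order $\beta n^{-1/2}+\beta^2$ in the radial direction. With pole $e'$, the vanishing of the gradient at $e'$ is the required identity.
\end{proof}

We use this pole from now on.

\begin{lemma}\label{lm:J}
For large $n$, we have $J+J'\le\frac12(\bar a^2+\bar b^2)+0.6\,G$.
\end{lemma}
\begin{proof}
By \eqref{eq:delta}, the distance $\delta$ forbidden between $A_h$ and $B_{h'}$ is given by $\frac n4\delta^2=(h+h')k(h,h')$, where $k\to1$ in $C^1$ on bounded sets. Let $A_h$ and $B_h$ be the whole sphere for $h<-H$ and empty for $h>H$. The distance $\delta$ remains forbidden, because nothing is forbidden when $h+h'<0$.

We first show that, for all $u,u'\in S^{n-2}$,
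\begin{equation}\label{eq:ab}
 a(u)+b(u')\le(1+o(1))\,\ell,\qquad\ell:=\tfrac n4|u-u'|^2.
\end{equation}
We may assume $\ell\le3H$. The equation $(h+h')k(h,h')=\ell$ defines $h'=\psi(h)$, with $\psi(h)=(1+o(1))\ell-h$ and $\psi'=-1+o(1)\ell$. We cannot have both $u\in A_h$ and $u'\in B_{\psi(h)}$. Hence
\[
 \varphi(h,u)+\varphi'(\psi(h),u')\le\one_{h\ge0,\ \psi(h)\ge0},
\]
and integration over $|h|\le5H$ gives \eqref{eq:ab}.

Let $Q_s(u)=\sup_{u'}\big(a(u')-\dist(u,u')^2/2s\big)$. This Hopf--Lax evolution is locally Lipschitz for $s>0$ and satisfies $\partial_sQ_s=\frac12|\nabla Q_s|^2$ almost everywhere (see \cite{BGL} for this method). By \eqref{eq:ab}, $a\le Q_s\le-b$ for all $s\le s_1$, where $s_1=(2-o(1))/n$. So $\frac12\int_0^{s_1}\|\nabla Q_s\|_2^2\dd s\le G$, and for some $s\le s_1$
\[
 \|\nabla Q_s\|_2^2\le(1+o(1))nG,\qquad\|Q_s-a\|_2^2\le\|a+b\|_2^2\le2HG.
\]
By Lemma~\ref{lm:centre}, $a-\bar a$ consists of harmonics of degree at least $2$. On these the Laplacian of $S^{n-2}$ has eigenvalues at least $2(n-1)$. It follows that
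\[
 \|a-\bar a\|_2,\ \|b-\bar b\|_2\le\big(2^{-1/2}+2\sqrt{2H}+o(1)\big)\sqrt G\le\sqrt{0.55\,G}.
\]

Direct integration for each $u$ gives
\[
 J=\tfrac12\|a\|_2^2+\iint_{-H<h'<h<H}\lambda(A_h\setminus A_{h'})\dd h\dd h'.
\]
To bound the double integral, note that $A_h\setminus A_{h'}\subset S_{h'}\cup(A_h\cap B_{-h'})$. Choose $h^*\in(h',h)$ such that the distance forbidden between $A_h$ and $B_{-h^*}$ equals the one forbidden between $A_{h^*}$ and $B_{-h'}$. This distance does not occur between $A_h\cap B_{-h'}$ and $A_{h^*}\cup B_{-h^*}$. So \eqref{eq:trivial} gives
\[
 \lambda(A_h\cap B_{-h'})\le\lambda(S_{h^*}).
\]
Since $\partial h^*/\partial h=1/2+o(1)$, the double integral is at most $2HG+6HG$. The same argument applies to $J'$, and $0.55+16H<0.6$.
\end{proof}

We now include points further from the pole. Choose $\rho'$ with $c(\rho'-r_2)\in[-H,-H/2]$ such that $m:=1-\lambda(F_{\rho'})=O(J')$. Put $z_\pm=\cos(\theta\mp\rho')$. Call $z_0$ \emph{admissible} if either
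\begin{enumerate}
\item[(a)] $t\le0$ and $z_0=z_-$; or
\item[(b)] $t_\infty\ge0$ and $z_0$ is a constant with $\lim g\cos r<z_0<0$.
\end{enumerate}

\begin{lemma}\label{lm:outer}
For admissible $z_0$, the part of $E$ where $z_0\le\ip xe\le z_+$ has measure $o(V)J'$. Consequently
\begin{equation}\label{eq:mass}
 \lambda\{x\in E:\ip xe\ge z_0\}\le V(r_1)-K+\frac{w(r_1)}c\big(\bar a+1.01J+o(1)J'\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $z=\cos\rho$ and $\kappa=\kappa(\rho,\rho')$. From \eqref{eq:kappa},
\[
 (1-z^2)(1-\kappa^2)=\frac{(z_+-z)(z-z_-)}{\sin^2\rho'}.
\]
In case (b), $z_0-z_-$ is positive and bounded away from zero, because $g\cos r\ge(2t-1)\cos r=\cos3r$ for $t\ge0$. In the variable $z$, the measure $\lambda$ has density $O(nV)\big((1-z^2)/\sin^2r\big)^{(n-3)/2}$.

Fix a small $\e>0$; the implied constants below do not depend on it. Those $z\in[z_0,z_+]$ with $1-\kappa^2<\e/(n-1)$ lie within $O(\e/n)$ of $z_+$, or of $z_-$ in case (a). There $1-z^2\le\sin^2r+O(1/n)$, as $|\sin3r|\le\sin r$ for $t\le0$. Also $\lambda(E_\rho)\le m$ by \eqref{eq:trivial}. So these $z$ contribute $O(\e mV)$.

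Since $m=o(1)$, Lemma~\ref{lm:expand} applies to all other $z$. They contribute at most
\[
 O(\e mnV)\int_{z_0}^{z_+}\Big(\frac{\Xi(z)}{\sin^2r}\Big)^{\frac{n-3}2}\dd z,\qquad
 \Xi(z)=1-z^2-(1-\e)\frac{(z_+-z)(z-z_-)}{\sin^2\rho'}.
\]
For small $\e$, the constant $\Xi''$ is positive and bounded away from zero. At $z_+$, and at $z_0$ in case (a), we have $\Xi\le\sin^2r+O(1/n)$. In case (b),
\[
 \Xi(z_0)=\frac{(z_0\cos r-t)^2}{\sin^2r}+O(\e)+o(1)<\sin^2r,
\]
because $t-\sin^2r=g\cos^2r$. Hence $\Xi\le\sin^2r+O(1/n)-\Omega(1)(z_+-z)(z-z_0)$, and the integral is $O(1/n)$. As $\e$ is arbitrary, the first claim follows.

The remaining points in \eqref{eq:mass} lie in $\cp(e,r_1+H/c)$. For $|h|\le H$ we have $w(r_1+h/c)=w(r_1)e^{(1+o(1))h}$, which gives \eqref{eq:mass}.
\end{proof}

\begin{proposition}\label{pr:local}
The following hold for large $n$.
\begin{enumerate}
\item[(i)] Suppose that $E=F$, $r_1=r_2=r$ and $z_0$ is admissible. Then $\bar a=-G/2$, $J\le G$ and
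\[
 \lambda\{x\in E:\ip xe\ge z_0\}\le V-K-VG/7.
\]
If $G=K=0$, the set on the left is $\cp(e,r)$ up to a null set.
\item[(ii)] Suppose that $t_\infty=0$ and $\ip xe\ge-1/2$ on $E\cup F$. If $\lambda(E)\ge V(r_1)$ and $\lambda(F)\ge V(r_2)$, then $E$ and $F$ are $\cp(e,r_1)$ and $\cp(e,r_2)$ up to null sets.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Here $J=J'$ and $\bar a=\bar b=-G/2$. Since $|\bar a|\le H$, Lemma~\ref{lm:J} gives $J\le0.31G$. Now apply Lemma~\ref{lm:outer}, recalling that $w(r)/c=V$.

(ii) The value $z_0=-1/2$ is admissible. Apply \eqref{eq:mass} to $E$ and, with the roles exchanged, to $F$. Writing $\Sigma=J+J'$, we get $G\le1.02\,\Sigma$ and $\bar a,\bar b\ge-1.02\,\Sigma$. Since $\bar a+\bar b\le0$, also $|\bar a|,|\bar b|\le1.02\,\Sigma$. Lemma~\ref{lm:J} now gives $\Sigma\le1.02(H+0.6)\Sigma$, so $\Sigma=0$. Then $K=K'=0$ by \eqref{eq:mass}, and Lemma~\ref{lm:outer} shows that the rest of $E$ and $F$ is null.
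\end{proof}

\section{The extremal sets}\label{sec:main}

\begin{theorem}\label{thm:main}
For every $\e>0$ there is $n_0$ such that $\alpha_t(n)=b_t(n)$ for all $n\ge n_0$ and $-1+\e\le t\le1/7-\e$. Up to a null set, every $\{t\}$-avoiding set of this measure is
\begin{itemize}
\item a cap of radius $r$, if $t\le-1/2$;
\item a cap of radius $r$ together with the opposite cap of radius $\pi-3r$, if $-1/2<t<0$;
\item a union of two caps of radius $r$ whose centres are at distance at least $4r$, if $t\ge0$.
\end{itemize}
\end{theorem}
\begin{proof}
Otherwise there is a sequence of $\{t\}$-avoiding sets $I$, not of the stated form, with $\lambda(I)\ge b_t(n)$, $n\to\infty$ and $t\to t_\infty\in(-1,1/7)$. Apply Proposition~\ref{pr:clusters}. By \eqref{eq:number} there are at most two clusters, and only one if $t_\infty<0$. Each has measure at most $(1+o(1))V$. Since $g<\cos2r$ in the limit, the caps $\cp(e_i,r+\e_1)$ are disjoint for some fixed $\e_1>0$. If there are two clusters and $t_\infty=0$, then $e_2=-e_1+o(1)$, and $(I_1,-I_2)$ is a pair of clusters at $e_1$ that avoids $-t$. We may assume that one of three cases holds along the whole sequence.

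\emph{Case 1: $nt\to-\infty$.} Two clusters would satisfy
\[
 \lambda(I_1)\lambda(I_2)\le(1+o(1))V(\pi/2-r)^2=o(V^2)
\]
by Proposition~\ref{pr:approx}(i). So there is only one. By Proposition~\ref{pr:approx}(ii), Section~\ref{sec:local} applies with $E=F=I$ and $r_1=r_2=r$. We use Proposition~\ref{pr:local}(i) with $z_0=z_-$. It remains to bound the measure $R$ of the part of $I$ where $\ip xe<z_-$.

If $\theta+\rho'\ge\pi$, then $t<-1/2$, and this part is given by $\rho>2\pi-\theta-\rho'$. Pair such a $\rho$ with $y=2\pi-\theta-\rho<\rho'$. Then $\kappa(\rho,y)=1$, so $\lambda(I_\rho)\le1-\lambda(I_y)$. Also $\sin\rho\le|t|\sin y$. Hence
\[
 R\le|t|^{n-2}\lambda(\cp(e,\rho')\setminus I)=o(1)(K+VJ).
\]

If $\theta+\rho'<\pi$, pair $\rho>\theta+\rho'$ with $y=\rho-\theta$. Then $\kappa(\rho,y)=-1$, so again $\lambda(I_\rho)\le1-\lambda(I_y)$. Let $w_2(y)=w(y+\theta)$ for $y\le\pi-\theta$ and $w_2(y)=0$ otherwise. Since $V(\pi-3r)=\int_r^\infty w_2$,
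\[
 R-V(\pi-3r)\le-\frac1c\iint\varphi(h,u)\,w_2(r+h/c)\dd h\dd\lambda(u).
\]
We have $\sin3r=(1+2t)\sin r$ and $|1+2t|^n\to0$. So $w_2(r)=o(w(r))$, and $w_2'=o(cw(r))$ on $|y-r|\le H/c$. The right-hand side is therefore $o(V)(|\bar a|+J)=o(V)G$.

In both cases $\lambda(I)\le b_t(n)-K/2-VG/8$, so $G=K=0$. Then, up to null sets, $I$ coincides with $\cp(e,r)$ on $\{\ip xe\ge z_-\}$, and the pairing above confines the rest of $I$ to $\cp(-e,\pi-3r)$. Thus $I$ has the stated form.

\emph{Case 2: $t<0$ and $nt$ is bounded.} Now $\pi-3r=r-O(1/n)$, so there are two clusters. Cut $I$ along the equator of $e_1$ into parts $E$ and $-F$, relabelling the clusters so that $\lambda(E)\ge\lambda(F)$. Define $r_1$ by $V(r_1)=\lambda(E)$. If $\lambda(E)\ge V$, then Propositions~\ref{pr:approx}(ii) and~\ref{pr:local}(i), applied to $(E,E)$ with $z_0=-1/2$, give $\lambda(E)=V$. So $r_1\le r$.

Put $r_2=\pi-\theta-r_1$. By the convexity of $V$ and the bound $2\lambda(E)\ge b_t(n)$, we have $\pi-3r\le r_2\le r_1\le r$. Convexity then gives
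\[
 V(r_1)+V(r_2)\le V(r)+V(\pi-3r)\le\lambda(E)+\lambda(F),
\]
and the first inequality is strict unless $r_1=r$. In particular $\lambda(F)\ge V(r_2)$. Apply Propositions~\ref{pr:approx}(ii) and~\ref{pr:local}(ii) to $(E,F)$, which avoids $-t=\cos(\pi-\theta)$. They show that $E$ and $F$ are concentric caps of radii $r_1$ and $r_2$, up to null sets. Hence $r_1=r$, and $I$ has the stated form.

\emph{Case 3: $t\ge0$.} There are two clusters, each of measure $(1+o(1))V$. We have
\[
 g^2\cos^2r-t=\frac{(1-7t)(1-t)}{2(1+t)}.
\]
As $t_\infty<1/7$, there is an admissible $z_0<-\sqrt{t_\infty}$. Apply Propositions~\ref{pr:approx}(ii) and~\ref{pr:local}(i) at each cluster, and call the resulting poles $e_1,e_2$ again. With $\Omega=\{x:\ip x{e_1}<z_0,\ \ip x{e_2}<z_0\}$, we get
\begin{equation}\label{eq:two}
 2V\le\lambda(I)\le2V-K_1-K_2-V(G_1+G_2)/7+\lambda(\Omega).
\end{equation}
If $\Omega$ is empty, then $G_i=K_i=0$ and $I$ is a union of two caps of radius $r$, up to a null set. Their centres are at distance at least $4r$, since otherwise $\ip{\one_I}{T_t\one_I}>0$.

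Suppose that $\Omega$ is not empty. Write $e_1=f\cos\beta+\nu\sin\beta$ and $e_2=f\cos\beta-\nu\sin\beta$, with $f,\nu$ orthonormal and $0<\beta\le\pi/2$. On $\Omega$ we have $\ip xf\cos\beta<z_0$. So $\cos\beta>|z_0|$ and
\[
 \lambda(\Omega)\le(1-z_0^2/\cos^2\beta)^{(n-1)/2}.
\]
Let $P$ be the set of points $p=yf+s\nu$ with $0<s<\sin r$, $|y|<\cos r$ and $\ip p{e_1}>\cos(r-H/c)$. Project the sphere onto the plane of $f$ and $\nu$. The parts of $I$ above $p\in P$ and above its mirror image $yf-s\nu$ form, after rescaling, a pair that avoids $(t-y^2+s^2)/(1-y^2-s^2)\in[-1,1]$. These two fibres lie in $\cp(e_1,r-H/c)$ and $\cp(e_2,r-H/c)$ respectively. So \eqref{eq:trivial} gives
\[
 K_1+K_2\ge\frac{n-2}{2\pi}\int_P(1-|p|^2)^{(n-4)/2}\dd p.
\]
Let $p_0$ be the point with $s=\sin r$ and $\ip{p_0}{e_1}=\cos r$. From $\cos2\beta\le g+o(1)$ we get $\sin\beta\ge\tan r-o(1)$, and hence
\[
 |p_0|^2\cos^2\beta=1-\sin\theta\sin\beta\le t+o(1).
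\]
Since $z_0^2>t_\infty$, the set $P$ contains a disc of fixed radius near $p_0$ on which $1-|p|^2$ exceeds $1-z_0^2/\cos^2\beta$ by a positive constant. Therefore $K_1+K_2>\lambda(\Omega)$ for large $n$, contradicting \eqref{eq:two}.
\end{proof}

By Proposition~\ref{pr:lower}, for each fixed $t\in(1/7,1)$ we have $\alpha_t(n)>b_t(n)$ for all large $n$. So the constant $1/7$ cannot be increased.

\section{Remaining cases}\label{sec:open}

The statement one would most like to have is that $\alpha_t(n)=b_t(n)$ for all $n\ge3$ and all $t\le0$. This includes the part of the conjecture of \cite{DP} that concerns obtuse angles, and we have not proved it. Our argument gives no explicit value of $n_0$, and does not show that $n_0$ stays bounded as $t\to-1$. It also leaves open the thresholds $t=\frac{k-2}{3k-2}$ with $k\ge3$, beginning with $t=1/7$, and the range $t\ge1/3$, where the centres of the clusters need no longer have negative inner products.

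\end{document}
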